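\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem,a4wide}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}[1]{{\mathbb{F}_{#1}}}
\newcommand{\QQbar}{{\overline{\QQ}}}
\newcommand{\QQl}{{\QQ_l}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\Affine}{{\mathbf{A}}}
\newcommand{\Gm}{{\mathbf{G}_{\mathrm{m}}}}
\newcommand{\shfO}{{\cal O}}
\newcommand{\shfA}{{\cal A}}
\newcommand{\shfL}{{\cal L}}
\newcommand{\shfM}{{\cal M}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\et}{{\mathrm{\acute et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}

\theorembodyfont{\sl}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

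\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\bf Proof.}]}%
{~\hspace{\fill}~$\square$\endtrivlist}

\begin{document}

\title{An irrational threefold that is smooth and proper over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this article we construct an algebraic space $X$, smooth and proper of
relative dimension three over $\Spec\ZZ$, none of whose geometric fibres is
stably rational. All these fibres are unirational, and the number of points
of $X$ over $\FF{q}$ is a polynomial in~$q$. The obstruction to rationality
is a Brauer class of order two, which is defined over $\ZZ$ and is non-zero
in every characteristic, including~$2$. The precise statement is
Theorem~\ref{thm:main}. The space $X$ is a small resolution of a conic
bundle of the kind considered by Artin and Mumford. The singular points of
this bundle are not rational, and they collide modulo primes. We do not
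try to prevent that. Instead we arrange, by a polynomial identity, that an
\'etale double cover splits over the whole singular locus. This is enough to
resolve the singularities in all characteristics at once. As a corollary,
$\rH^3(X(\CC),\ZZ)$ is a finite group of even order.

The motivation is the problem of describing what can be smooth and proper
over~$\ZZ$; see \cite[pp.~242--243]{Mazur} and the introductions of
\cite{Schroeer} and~\cite{BMP}. The examples recorded there are flag
varieties, toric varieties, Hilbert schemes of points on rational surfaces,
projective bundles and blow-ups, and some special Fano varieties. All have
rational complex fibre, and it has been asked whether smoothness and
properness over $\ZZ$ force rationality~\cite{MO}. The stacks
$\overline{\shfM}_{g,n}$ show that the answer is negative if points are
allowed to have automorphisms. Our theorem shows that it is negative for
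algebraic spaces, already for unirational threefolds. No uniruled example
of smaller dimension exists: a uniruled surface with $b_1=0$ is rational,
and $b_1=0$ because there are no non-zero abelian schemes over~$\ZZ$.

The use of algebraic spaces is a real restriction. Our $X$ is not a scheme
(Proposition~\ref{prop:notscheme}), and we do not settle the question for
schemes.

\subsection*{Earlier work}

Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} proved that the
generic fibre of a smooth proper $\ZZ$-scheme has $h^{p,q}=0$ for $p\ne q$
and $p+q\le3$. So an intermediate Jacobian cannot be used to show that such
a threefold is irrational. Schr\"oer \cite{Schroeer} proved that there is no
Enriques surface over~$\ZZ$, and Bernasconi, Martin and Patakfalvi
\cite{BMP} describe the possibilities for other surfaces.

The invariant that we use is due to Artin and Mumford~\cite{AM}. To see that
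our class is unramified we write it in two ways with different ramification
loci, following Colliot-Th\'el\`ene and Ojanguren~\cite{CTO}.
Non-projective small resolutions of the Artin--Mumford double solid are
studied by Ingalls and Kuznetsov~\cite{IK}, and small resolutions in mixed
characteristic by Cynk and van Straten~\cite{CvS}. Conic bundles with
non-trivial Brauer group in characteristic~$2$ were constructed by Auel,
Bigazzi, B\"ohning and von Bothmer~\cite{ABBB}. The new point here is to
obtain one model that is smooth at every prime.

\subsection*{Terminology, conventions}

For a scheme or algebraic space $S$ we put $\Br(S)=\rH^2(S_\et,\Gm)$. If $S$
is a regular integral noetherian scheme, then $\Br(S)$ injects into the
Brauer group of its function field, and we regard it as a subgroup. By the
Mayer--Vietoris sequence, a class that lies in $\Br(S_i)$ for all members
$S_i$ of a finite open cover of $S$ lies in~$\Br(S)$. A smooth conic bundle
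over $S$ defines an element of~$\Br(S)$. Our general reference for Brauer
groups is~\cite{CTS}.

A quadratic form on a vector bundle of rank three defines a conic bundle
inside the bundle of lines. If $S$ is smooth over $\ZZ$ and $f$ is a
function on~$S$, then ``$df\ne0$ at $b$'' refers to the image of $df$ in
$\Omega^1_{S/\ZZ}\otimes\kappa(b)$.

\section{Results}

Define polynomials in $\ZZ[y]$ by
$$\chi=y^2-4,\qquad h=y(1-y),\qquad P=1+\chi h,\qquad N=1-\chi^2hP\;.$$
The degrees of $P$ and $N$ are $4$ and~$10$. Both have leading
coefficient~$-1$.

\begin{theorem}\label{thm:main}
There exist an algebraic space $X$, smooth and proper of relative
dimension~$3$ over~$\ZZ$, and an element $\alpha\in\Br(X)$ of order~$2$ with
the following properties. Let $k$ be any algebraically closed field.
\begin{itemize}
\item[i)] The fibre $X_k$ is irreducible and birational to the hypersurface
\begin{equation}\label{eq:main}
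u^2+yuv+v^2=t\,(t-1)\,\bigl(t-N(y)\bigr)
\end{equation}
in $\Affine^4_k$. It is separably unirational.
\item[ii)] The image of $\alpha$ in $\Br(k(X_k))$ is non-zero, and $X_k$ is
not stably rational.
\item[iii)] For every prime power $q$ we have
$\#X(\FF{q})=q^3+5q^2+5q+1$.
\end{itemize}
\end{theorem}

Taking products with projective spaces gives examples of every relative
dimension at least three.

\section{Some Results on Conic Bundles}

Let $C=\PP^1_\ZZ$, with coordinate~$\theta$, and consider the double cover
$$C\longrightarrow\PP^1_\ZZ\;,\qquad y=\theta+\theta^{-1}\;.$$
It is finite and flat. We write $\shfA$ for the direct image of~$\shfO_C$,
and for its pull-back to any scheme over~$\PP^1_\ZZ$. Over the affine
$y$-line we have $\shfA=\ZZ[y][\theta]/(\theta^2-y\theta+1)$, with norm
$$\Nm(u+v\theta)=u^2+yuv+v^2\;.$$
The element $\delta=2\theta-y$ satisfies $\delta^2=\chi$. The cover is
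\'etale outside the locus $\chi=0$. It splits over the section $y=\infty$,
whose inverse image consists of $\theta=0$ and $\theta=\infty$.

We need two smoothness criteria. The first applies where the cover is
\'etale.

\begin{lemma}\label{lemma:etale}
Let $S$ be a smooth $\ZZ$-scheme with a morphism to
$\PP^1_\ZZ\setminus\{\chi=0\}$, and let $f$ be a function on~$S$. The conic
bundle
$$\Nm(W)=fs^2\;,\qquad (W,s)\in\shfA\oplus\shfO_S\;,$$
is smooth over $S$ where $f\ne0$. It is smooth over $\ZZ$ at all points
except possibly those where $W=0$, $f=0$ and $df=0$.
\end{lemma}

\begin{proof}
The bilinear form attached to the norm of an \'etale quadratic algebra is
non-degenerate, in characteristic~$2$ as well. So at a point with $W\ne0$
some partial derivative in the direction of $\shfA$ is non-zero. At a point
with $W=0$ we have $s\ne0$ and $f=0$, and the differential of the equation
is~$-s^2df$.
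\end{proof}

The second criterion is for use where the cover ramifies. For functions $L$
and $M$ on a scheme over the affine $y$-line, put
\begin{equation}\label{eq:Phi}
\Phi_{L,M}(u,v,s)=u^2+yuv+v^2-Lvs+LMs^2\;.
\end{equation}
This also makes sense if $L$ and $M$ are sections of a line bundle~$\shfL$;
it is then a quadratic form on $\shfA\oplus\shfL^{-1}$. Its
half-discriminant is $-L(L+\chi M)$, so the conic $\Phi_{L,M}=0$ is smooth
wherever $L(L+\chi M)\ne0$. For $w=u+v\theta$, the element $\delta w$ has
trace $\chi v$ and norm $-\chi\Nm(w)$. This gives the identity
\begin{equation}\label{eq:change}
\Nm(Ls+\delta w)-L(L+\chi M)\,s^2=-\chi\,\Phi_{L,M}(u,v,s)\;.
\end{equation}
Hence, where $\chi$ is invertible, the substitution $W=Ls+\delta w$
identifies the conic bundle $\Phi_{L,M}=0$ with the one of
Lemma~\ref{lemma:etale} for $f=L(L+\chi M)$.

\begin{lemma}\label{lemma:wall}
Let $S$ be an open subscheme of $\Spec\ZZ[y,\xi]$ and let $b\in S$ be a
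point with $\xi=0$. Suppose that $L=c\,\xi$, and that $c$ and $M$ are
invertible at~$b$. Then the conic bundle $\Phi_{L,M}=0$ is smooth over $\ZZ$
at all points above~$b$.
\end{lemma}

\begin{proof}
Above $b$ we have
$$\Phi=u^2+yuv+v^2\;,\qquad \partial\Phi/\partial y=uv\;,\qquad
  \partial\Phi/\partial\xi=c\,s\,(Ms-v)\;.$$
If the first two expressions vanish, then $u=v=0$. In that case $s\ne0$ and
the third is~$cMs^2\ne0$.
\end{proof}

\medskip

We now turn to a conic bundle whose discriminant has two smooth branches
that meet. In the next proposition the branches need not meet transversally
in any characteristic, and their intersection need not be \'etale
over~$\ZZ$.

\begin{proposition}\label{prop:small}
Let $S$ be as in Lemma~\ref{lemma:etale}. Let $e$ and $g$ be sections of
line bundles on $S$ such that $eg$ is a section of a square~$\shfM^2$.
Assume that $de\ne0$ along $e=0$ and that $dg\ne0$ along $g=0$. Let $\Sigma$
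be the locus $e=g=0$ with its reduced structure, and assume that the \'etale
double cover $\tilde S=S\times_{\PP^1}C\to S$ has a section over~$\Sigma$.
Let $Y\to S$ be the conic bundle $\Nm(W)=eg\,s^2$ defined on
$\shfA\oplus\shfM^{-1}$.

Then there exist an algebraic space~$X$, smooth over~$\ZZ$, and a proper
morphism $X\to Y$ such that:
\begin{itemize}
\item[i)] above a point $z$ of $Y$ that lies over $\Sigma$ and has $W=0$ the
fibre is $\PP^1_{\kappa(z)}$, and outside these points $X\to Y$ is an
isomorphism;
\item[ii)] there is an open subscheme $U\subset\tilde S$ such that
$U\times_S\Sigma\to\Sigma$ is an isomorphism and $X_U=X\times_SU$ is a
scheme.
\end{itemize}
\end{proposition}

\begin{proof}
The inverse image of $\Sigma$ in $\tilde S$ is the disjoint union of two
closed copies of~$\Sigma$. Let $U$ be the complement of one of them. Over
$U$ we have $\shfA\simeq\shfO\times\shfO$, so $Y_U$ is given by
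$$W_1W_2=eg\,s^2\;.$$
Let $X_U$ be the blow-up of $Y_U$ in the ideal $I=(W_1,e)$.

The function $e$ is not a zero divisor on~$Y_U$, which is flat over~$U$.
At a point where $W_2\ne0$ we have $I=(e)$. At a point where $W_1=W_2=0$ and
$g\ne0$ we have $s\ne0$ and $I=(W_1)$. So $I$ is invertible except at the
points $W_1=W_2=e=g=0$. Outside these points $X_U=Y_U$, and this is smooth
over $\ZZ$ by Lemma~\ref{lemma:etale}.

Near the remaining points we trivialise the line bundles and set $s=1$. The
two charts of the blow-up are hypersurfaces in $U\times\Affine^2$:
\begin{equation}\label{eq:charts}
\begin{array}{lll}
\varphi W_2=g\;,&\quad\hbox{with}\quad&W_1=\varphi e\;;\\
\psi W_1=e\;,&\quad\hbox{with}\quad&W_2=\psi g\;.
\end{array}
\end{equation}
Indeed, both hypersurfaces are flat over~$U$, so $e$ is not a zero divisor
on them and there is no torsion to remove. They are smooth over~$\ZZ$,
because $dg\ne0$ along $g=0$ and $de\ne0$ along $e=0$. The fibre above a
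point $W_1=W_2=e=g=0$ is the projective line with coordinate
$\varphi=\psi^{-1}$.

It remains to descend. Put $S^\circ=S\setminus\Sigma$. Then $S^\circ$ and
$U$ form an \'etale cover of~$S$. We have $Y|_{S^\circ}$ over the first and
$X_U$ over the second, and $X_U=Y_U$ above~$S^\circ$. The scheme
$U\times_SU$ is the disjoint union of the diagonal and an open subscheme
lying over~$S^\circ$, because $U\to S$ is an isomorphism over~$\Sigma$. On
the diagonal we take the identity of~$X_U$. On all other overlaps both
pull-backs are pull-backs of~$Y$, and we take the canonical identification.
This is a descent datum. The cocycle condition holds because every triple
overlap is the disjoint union of a diagonal part and a part lying
over~$S^\circ$. \'Etale descent is effective for algebraic spaces, so we
obtain $X\to Y$. Properness, smoothness and assertion~(i) can be checked on
the cover.
\end{proof}

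\section{Proof of the Main Theorem}

The choice of $P$ and $N$ is explained by the following lemma.

\begin{lemma}\label{lemma:split}
The closed subschemes $\{\chi h=0\}$, $\{P=0\}$, $\{N=0\}$ and
$\{y=\infty\}$ of $\PP^1_\ZZ$ are pairwise disjoint. The cover
$C\to\PP^1_\ZZ$ has a section over each of the last three.
\end{lemma}

\begin{proof}
The polynomials $\chi h$, $P$ and $N$ have leading coefficient~$-1$. So
their zero schemes are finite over~$\ZZ$, closed in~$\PP^1_\ZZ$ and disjoint
from $y=\infty$. They are disjoint from each other because
$P\equiv1\bmod\chi h$ and $N\equiv1\bmod\chi hP$.

For every $F\in\ZZ[y]$ one has
\begin{equation}\label{eq:identity}
(1-2F)^2+y\,(1-2F)(yF)+(yF)^2=1+\chi F(1-F)\;.
\end{equation}
Call the right-hand side~$F'$. Suppose that $y$ divides $F(1-F)$. Then
$F'\equiv1$ modulo~$y$ and modulo~$F$, so $yF$ is invertible in
$\ZZ[y]/(F')$. By~(\ref{eq:identity}), the element $(2F-1)/(yF)$ of this
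ring is a root of $\theta^2-y\theta+1$. It therefore defines a section of
the cover over $\{F'=0\}$.

For $F=y$ we get $F'=P$. For $F=P$ we have $1-F=-\chi h$, which is divisible
by~$y$, and we get $F'=N$. The section over $y=\infty$ is $\theta=0$.
\end{proof}

By the lemma, $\PP^1_\ZZ$ is the union of the open subschemes
$$V_0=\PP^1_\ZZ\setminus\{\chi h=0\}\qquad\hbox{and}\qquad
  V_1=\Spec\ZZ[y,1/PN]\;.$$
We construct a model of~(\ref{eq:main}) over each of them. Put
$$a_1=t\;,\qquad a_2=\frac{t-N}{t-1}\;.$$
Up to a square, the right-hand side of~(\ref{eq:main}) is~$a_1a_2$.

\medskip

\noindent{\it The model over $V_0$.}
Let $B_0=V_0\times\PP^1$, with $t=t_1/t_0$ on the second factor. Write
$N=n_1/n_0$, where $n_0$ and $n_1$ are sections of $\shfO(10)$ on
$\PP^1_\ZZ$ and $n_0$ vanishes only at $y=\infty$. They have no common zero,
as $N$ has leading coefficient~$-1$. Put
$$g=t_0t_1(t_1-t_0)\;,\qquad e=n_0t_1-n_1t_0\;.$$
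Then $eg$ is a section of the square of $\shfM=\shfO(5,2)$. The zero scheme
of $g$ consists of three disjoint sections of $B_0\to V_0$, and that of $e$
is a fourth section. The locus $\Sigma=\{e=g=0\}$ is isomorphic to the
reduced subscheme of $V_0$ on which $N$ takes one of the values $0$, $1$,
$\infty$. Since $N-1=-\chi^2hP$, this is the reduced subscheme underlying
the disjoint union of $\{N=0\}$, $\{P=0\}$ and $\{y=\infty\}$. By
Lemma~\ref{lemma:split}, the hypotheses of Proposition~\ref{prop:small}
hold. We obtain
$$X_0\longrightarrow Y_0\longrightarrow B_0\;,$$
with $X_0$ smooth over $\ZZ$ and proper over~$V_0$. We keep the notation $U$
and $X_U$ of that proposition.

\medskip

\noindent{\it The model over $V_1$.}
Here we use the coordinate $m=m_1/m_0$ defined by $t=1+\chi m$. Then
$$a_1=1+\chi m\;,\qquad a_2=1+\chi hP/m\;.$$
Let $B_1$ be the blow-up of $V_1\times\PP^1$ in the subscheme $h=m_1=0$.
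The centre consists of two disjoint $\ZZ$-points, lying over $y=0$ and
$y=1$. So $B_1$ is smooth over~$\ZZ$. Let $E$ be the exceptional divisor.
Define line bundles, each with two generating sections, by
$$\begin{array}{lll}
\shfL_1=\shfO(1)\;,&L_1=m_0\;,&M_1=m_1\;;\\
\shfL_2=\shfO(1)(-E)\;,\quad&L_2=m_1\;,\quad&M_2=hPm_0\;.
\end{array}$$
The second pair generates because $P$ is invertible on~$V_1$. We have
$a_i=(L_i+\chi M_i)/L_i$. Let $D_i\subset B_1$ be the divisor
$L_i(L_i+\chi M_i)=0$. It is contained in the open set where $M_i\ne0$.
These two open sets are easily described.
\begin{itemize}
\item The set $M_1\ne0$ contains $D_1$ in its open subset $m_1\ne0$, which
is $V_1\times\Affine^1$ with coordinate $\xi=1/m$. There
$(L_1:M_1)=(\xi:1)$, and $D_1$ is given by $\xi(\xi+\chi)=0$.
\item The set $M_2\ne0$ is $V_1\times\Affine^1$ with coordinate $\xi=m/h$.
There $(L_2:M_2)=(\xi:P)$, and $D_2$ is given by $\xi(\xi+\chi P)=0$.
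\end{itemize}
On the second set $L_1$ is invertible and $a_1=1+\chi h\xi$. On the two
components of $D_2$ this function equals $1$ and~$N$, which are invertible
on~$V_1$. Therefore
\begin{equation}\label{eq:disjoint}
D_1\cap D_2=\emptyset\;.
\end{equation}

Define sections of $\shfL=\shfL_1\otimes\shfL_2$ by
$$L=L_1L_2\;,\qquad M=L_1M_2+M_1L_2+\chi M_1M_2\;.$$
Then $L+\chi M=(L_1+\chi M_1)(L_2+\chi M_2)$. Let $X_1\to B_1$ be the conic
bundle $\Phi_{L,M}=0$. Its discriminant divisor is $D_1+D_2$.

We claim that $X_1$ is smooth over~$\ZZ$. It suffices to check this above a
point $b$ of~$D_i$. Let $j$ be the other index. By~(\ref{eq:disjoint}), both
$L_j$ and $L_j+\chi M_j$ are invertible at~$b$. If $\chi\ne0$ at~$b$, the
two components of $D_i$ do not meet there, so $L(L+\chi M)$ has non-zero
differential at~$b$. We conclude by~(\ref{eq:change}) and
Lemma~\ref{lemma:etale}. If $\chi=0$ at~$b$, then $\xi=0$ at~$b$. Near $b$
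the section $L$ is a unit times~$\xi$, and at $b$ we have $M=M_iL_j\ne0$. We
conclude by Lemma~\ref{lemma:wall}.

\medskip

\noindent{\it Gluing.}
Over $V_0\cap V_1$ the function $\chi hPN$ is invertible. There the blow-up
$B_1\to V_1\times\PP^1$ and the map $X_0\to Y_0$ are isomorphisms. We
identify $B_1$ with $B_0$ by $(t_0,t_1)=(m_0,m_0+\chi m_1)$. Then
$$L(L+\chi M)=\chi^{-2}\,t_0t_1(t_1-t_0)(t_1-Nt_0)\;.$$
After trivialising $\shfO(5)$ over the affine $y$-line, the right-hand side
is~$\chi^{-2}eg$. By~(\ref{eq:change}), the map
$(w,s)\mapsto(Ls+\delta w,\,s/\chi)$ identifies $X_1$ with~$X_0$ over
$V_0\cap V_1$. Gluing gives
$$X\longrightarrow B\longrightarrow\PP^1_\ZZ\;.$$
Properness over $\PP^1_\ZZ$ can be checked over $V_0$ and~$V_1$. So $X$ is
smooth and proper over~$\ZZ$, of relative dimension three.

Both arrows are surjective with geometrically connected fibres. Hence $X_k$
is connected, and being smooth it is irreducible. Its function field is
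that of the conic~(\ref{eq:main}) over $K=k(y,t)$. The extension
$K'=k(\theta,t)$ of $K$ is separable of degree~$2$, and over $K'$ the conic
is a projective line. So $k(X_k)$ has a separable quadratic extension that
is purely transcendental over~$k$. This proves~(i).

\medskip

\noindent{\it The Brauer class.}
For $a\in\QQ(y,t)^\times$ let $(\theta,a)$ be the class of the cyclic
algebra attached to $a$ and the extension $\QQ(\theta,t)/\QQ(y,t)$. It is
the class of the conic $\Nm(W)=as^2$. It is multiplicative in~$a$, and it
vanishes if and only if $a$ is a norm. We use the same notation for $K'/K$.

The class of the generic fibre of $X\to B$ is $(\theta,a_1a_2)$, and it
vanishes in the function field of~$X$. So $(\theta,a_1)$ and $(\theta,a_2)$
have the same image $\alpha$ in the Brauer group of that field, and
$2\alpha=0$.

The class $(\theta,a_1)$ is represented by a smooth conic bundle over each
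of the open sets
$$B_1\setminus D_1\qquad\hbox{and}\qquad B_0\setminus\{t_0t_1=0\}\;,$$
namely by $\Phi_{L_1,M_1}=0$ and by $\Nm(W)=t_0t_1s^2$. Likewise
$(\theta,a_2)$ is represented by a smooth conic bundle over each of
$$B_1\setminus D_2\qquad\hbox{and}\qquad
  B_0\setminus\{(t_1-t_0)e=0\}\;,$$
namely by $\Phi_{L_2,M_2}=0$ and by $\Nm(W)=(t_1-t_0)e\,s^2$.
By~(\ref{eq:disjoint}), these four open sets cover $B\setminus\Sigma$. Let
$T$ be the inverse image of $\Sigma$ in~$X$. Then $X\setminus T$ is a
regular integral scheme, and we have shown that
$\alpha\in\Br(X\setminus T)$.

The \'etale map $X_U\to X$ is an isomorphism over~$T$. By excision we get a
commutative diagram with exact rows:
$$\begin{array}{ccccccc}
\rH^2_T(X,\Gm)&\to&\Br(X)&\to&\Br(X\setminus T)&\to&\rH^3_T(X,\Gm)\\
\|&&\downarrow&&\downarrow&&\|\\
\rH^2_T(X_U,\Gm)&\to&\Br(X_U)&\to&\Br(X_U\setminus T)&\to&
\rH^3_T(X_U,\Gm)
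\end{array}$$
Here $X_U$ is a regular integral scheme. So
$\Pic(X_U)\to\Pic(X_U\setminus T)$ is surjective and
$\Br(X_U)\to\Br(X_U\setminus T)$ is injective, which gives
$\rH^2_T(X_U,\Gm)=0$. The function field of $X_U$ contains~$\theta$, so
$\alpha$ maps to zero in $\Br(X_U\setminus T)$. It follows that $\alpha$
extends uniquely to an element of $\Br(X)$, and that this element is killed
by~$2$.

\medskip

\noindent{\it Irrationality.}
Over a dense open subset of $B$ that meets every fibre of
$B\to\Spec\ZZ$, the class $\alpha$ is the pull-back of the class of the
smooth conic bundle $\Nm(W)=ts^2$. So its image in $\Br(k(X_k))$ is the
image of $(\theta,a_1)\in\Br(K)$.

The valuations of $K$ along $t=0$ and along $t=1$ are inert in~$K'$, so
norms have even order at both. The function $a_1$ has order $1$ along $t=0$.
The function $a_2$ has order $-1$ along $t=1$, since $N\ne1$ in~$k[y]$.
Hence $(\theta,a_1)$ and $(\theta,a_2)$ are both non-zero. By Amitsur's
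theorem \cite[Thm.~5.4.1]{GS}, the kernel of $\Br(K)\to\Br(k(X_k))$ is
generated by the class $(\theta,a_1)+(\theta,a_2)$ of the conic. So
$(\theta,a_1)$ is not in this kernel, and $\alpha$ is non-zero in
$\Br(k(X_k))$.

Suppose that $X_k\times\PP^r$ is birational to $\PP^n_k$. The valuative
criterion holds for proper algebraic spaces without extending the valuation
ring. So the resulting rational map from $\PP^n_k$ to $X_k$ is defined on an
open set $\Omega$ whose complement has codimension at least two. Removing
such a closed set from a regular scheme does not change the Brauer group
\cite[Thm.~1.1]{Cesnavicius}. Therefore $\Br(\Omega)=\Br(\PP^n_k)=0$, and
$\alpha$ vanishes in a purely transcendental extension of~$k(X_k)$. But the
Brauer group of a field injects into that of any purely transcendental
extension. This contradiction proves~(ii).

\medskip

\noindent{\it The number of points.}
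The fibres of $B\to\PP^1$ are projective lines, except that those over $y=0$
and $y=1$ consist of two lines meeting in a point. So
$\#B(\FF{q})=(q+1)^2+2q$.

For $y\in\PP^1(\FF{q})$ let $1+\eta(y)$ be the number of points of
$C(\FF{q})$ above~$y$. As $C$ is a projective line, $\sum_y\eta(y)=0$. We
compare the number of points in each fibre of $X\to B$ with $q+1$.

Suppose that $\chi(y)=0$, so that $\eta(y)=0$. The singular conics above $y$
are those with $L=0$. They are double lines and have $q+1$ points.

Suppose that $\chi(y)\ne0$ or $y=\infty$. The singular conics above $y$ lie
over four sections of $B\to\PP^1$. Each is the pair of lines $\Nm(W)=0$,
with $q+1+\eta(y)q$ points. Two of the sections meet only at a point
of~$\Sigma$. There $\eta(y)=1$, and the exceptional line of
Proposition~\ref{prop:small} brings the number of points to $q+1+2q$.

So for every $y$ the total excess is $4\eta(y)q$, and
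$$\#X(\FF{q})=(q+1)\,\#B(\FF{q})+4q\sum_y\eta(y)=(q+1)(q^2+4q+1)\;.$$
This proves~(iii) and completes the proof of Thm.~\ref{thm:main}.

\section{The Cohomology}

We use the following case of a theorem of van den Bogaart and Edixhoven
\cite[Thm.~2.1]{BE}. Let a Deligne--Mumford stack be smooth and proper of
pure relative dimension over~$\ZZ$, and let its number of points over every
$\FF{q}$ be $\sum_ic_iq^i$. Then the $l$-adic cohomology of its geometric
generic fibre vanishes in odd degrees, and in degree $2i$ it is isomorphic
to $\QQl(-i)^{c_i}$ as a representation of $\Gal(\QQbar/\QQ)$.

\begin{corollary}\label{cor:main}
For every prime~$l$, the groups $\rH^i(X_{\QQbar,\et},\QQl)$ vanish for odd
$i$. For $i=0,2,4,6$ they are isomorphic to
$$\QQl\;,\qquad\QQl(-1)^5\;,\qquad\QQl(-2)^5\;,\qquad\QQl(-3)\;.$$
The group $\rH^3(X(\CC),\ZZ)$ is finite and contains an element of
order~$2$.
\end{corollary}

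\begin{proof}
The first statement follows from Thm.~\ref{thm:main}(iii) and the theorem
just quoted. It implies that $\rH^3(X(\CC),\ZZ)$ is finite.

By Moishezon's theorem \cite{Moishezon}, a sequence of blow-ups along smooth
centres turns $X(\CC)$ into a smooth projective variety~$X'$. Such blow-ups
do not change the torsion subgroup of~$\rH^3$. By the valuative criterion,
the local ring of any point of codimension one of $X'$ maps to~$X_\CC$. So
$\alpha$ is unramified on~$X'$, and by purity it is a non-zero element of
$\Br(X')$. As $X'$ is unirational, $\rH^2(X',\shfO)=0$. Hence $\Br(X')$ is
isomorphic to the torsion subgroup of $\rH^3(X'(\CC),\ZZ)$; see~\cite{AM}
or \cite[Ch.~4]{CTS}.
\end{proof}

Thus for algebraic spaces the vanishing of $\rH^3$ in the theorem of
Fontaine and Abrashkin has no analogue with integral coefficients. Finally
we justify the restriction made in the introduction.

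\begin{proposition}\label{prop:notscheme}
The exceptional curves of $X_0\to Y_0$ over $\CC$ are numerically trivial
on~$X_\CC$. In particular, $X$ is not a scheme.
\end{proposition}

\begin{proof}
The fibre of $X\to B$ above a point of $\Sigma(\CC)$ is a chain
$\ell_1\cup\ell\cup\ell_2$. Here $\ell$ is the exceptional curve and
$\ell_i$ is the strict transform of the line $W_i=0$. Above a general point
of either branch of the discriminant, the two lines of the conic are
exchanged by monodromy, because $C_\CC$ is irreducible. So they are
numerically equivalent. The charts~(\ref{eq:charts}) show how they
specialise. Along $e=0$ they tend to $\ell_1+\ell$ and~$\ell_2$. Along $g=0$
they tend to $\ell_1$ and $\ell_2+\ell$. The two relations together give
$2\ell\equiv0$.

If $X_\CC$ were a scheme, a point of $\ell$ would have an affine open
neighbourhood. Its complement would be a divisor that meets $\ell$ without
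containing it, and so has positive degree on~$\ell$.
\end{proof}

\end{document}
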